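# The limit shape and arctic curve of coupled tilings of the Aztec diamond

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit shape of the interacting $k$-tilings of the Aztec diamond associated with LLT polynomials, for every $k\ge2$ and every interaction strength $t\neq1$. The height functions of the $k$ colours lock together: their differences have exponential tails, uniformly in the size of the diamond. The common limit shape is given by a linear integral equation. The arctic curve is explicit, touches the boundary $k+3$ times and has exactly $k-1$ cusps. We also obtain the exact free energy at every interior slope. The proof uses neither the Bethe ansatz nor stochastic monotonicity.

## 1. Introduction

### 1.1 The model

Shade the Aztec diamond of rank $M$ as a checkerboard, with gray squares along the south-east side. A domino has type S, W, N or E if its gray square lies respectively to the right of, above, to the left of or below its white square.

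A *$k$-tiling* is a tuple $(\tau_1,\dots,\tau_k)$ of domino tilings, indexed by *colours*. An *interaction* is a white square together with colours $c<d$ whose dominoes at that square have types (S,S), (S,N), (S,W) or (W,N), in this order. Fix $a,t>0$ and choose a $k$-tiling with probability proportional to
$$a^{\#\mathrm S}\,t^{\#\text{interactions}} .$$
This is the model of [CGK, KN] with constant weights, $a$ being the product of the two horizontal weights. Throughout, the index $l$ runs from $0$ to $k-1$. Corteel, Gitlin and Keating [CGK] proved that the partition function is
$$\mathcal Z_M=\prod_l(1+at^l)^{M(M+1)/2}.\tag{1}$$

Rotate the diamond so that its south-east side is at the bottom. The squares form rows $0,\dots,2M$. Even rows are gray, with sites $1,\dots,M$. Odd rows are white, with sites $0,\dots,M$. White site $i$ is matched to site $i$ below (E), site $i+1$ below (S), site $i$ above (N) or site $i+1$ above (W). Squares of N and W dominoes are *particles*, and the others are *holes*.

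The *height* $h_c(i,m)$ is the number of particles of colour $c$ in row $2m$ at sites $>i$. The increment $h_c(i,m+1)-h_c(i,m)$ is $1$ if site $i$ of row $2m+1$ has type S or W, and $0$ otherwise. Put
$$h^M(x,y)=M^{-1}\sum_c h_c(Mx,My),$$
interpolated bilinearly. This function belongs to the compact set $\mathcal H$ of Lipschitz functions $h$ on $[0,1]^2$ with *slope* $(-h_x,h_y)\in[0,k]^2$ and boundary values $k\min(y,1-x)$.

### 1.2 Previous work

At $t=1$ the colours are independent, and the arctic circle and limit shape are classical [JPS, CEP]. At $t=0$ and $t=\infty$ the arctic curve was found in [CGK] through a bijection with a single tiling. Aggarwal, Borodin and Wheeler [ABW] found the asymptotics of a fixed number of rows of a related LLT measure.

Keating and Nicoletti [KN] constructed a shuffling algorithm for general $t$. Their simulations show limit shapes, cusps, and an unexplained agreement between the colours. To my knowledge, none of these observations has been proved for $t\notin\{0,1,\infty\}$, and no formula has been conjectured.

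Among other non-determinantal models, limit shapes are known for the five-vertex model [GKW]. For alternating sign matrices, the arctic curve is due to Aggarwal [Ag] and the limit shape to Bufetov and Obukhov [BO]. An extension to the six-vertex model is announced in [Bu]. These models have a single height function, and the proofs use the Bethe ansatz, monotonicity, or both.

### 1.3 Results

Let $k\geq 2$, $0<t<1$ and $q=\sqrt t$. The restriction on $t$ loses nothing: a half-turn with reversal of the colours exchanges the parameters $(t,a)$ and $(1/t,at^{k-1})$ (Section 2).

**Theorem 1 (locking).** For every $M$, every point $(i,m)$ and every integer $n\ge1$,
$$\mathbb P\Big(\max_{c,d}|h_c(i,m)-h_d(i,m)|>(k-1)n\Big)\le k\,t^n .$$

To describe the limit shape, set
$$w_0=\frac1k,\qquad w_j=\frac{1-t^{|j|}}{1-t^{k|j|}}\ \ (j\ne0),\qquad K(\phi)=\frac1{2\pi}\sum_{j\in\mathbb Z}(1-w_j)e^{\mathrm ij\phi}.$$
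For $0\le\theta\le\pi$, let $Z_\theta$ be the unique solution on the circle of
$$Z_\theta(\phi)=1+\int_{-\theta}^{\theta}K(\phi-\psi)Z_\theta(\psi)\,d\psi .$$
Let $\mu_\theta$ and $\nu_\theta$ be the restrictions of $Z_\theta\,d\phi/2\pi$ to $|\phi|<\theta$ and to $\theta<|\phi|\le\pi$. The mass $\rho(\theta)$ of $\mu_\theta$ increases from $0$ to $k$, so we use $\rho$ and $\theta$ interchangeably as variables. For real $p$ define
$$f(\phi)=\log|1+e^{p+\mathrm i\phi}|,\qquad g(\phi)=\sum_l\log|1-at^le^{p+\mathrm i\phi}|,$$
$$A=\int f\,d\mu_\theta,\qquad B=\int g\,d\nu_\theta,\qquad V=(1-x)\rho-(1-y)A_p+yB_p .$$
Subscripts on $A$, $B$, $V$ and similar functions denote partial derivatives.

Let $\mathbb S$ be the closed strip $\{\zeta=p+\mathrm i\theta:0\le\theta\le\pi\}$, punctured at $\mathrm i\pi$ and at the $k$ points $-\log(at^l)$. Its lower line consists of intervals $I_0,\dots,I_k$, from left to right. Its upper line consists of $I_{\rm N}$, where $p<0$, and $I_{\rm W}$, where $p>0$. On these intervals $V$ does not depend on $\zeta$:
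$$V|_{I_j}=jy,\qquad V|_{I_{\rm N}}=k(1-x),\qquad V|_{I_{\rm W}}=k(y-x).\tag{2}$$

Write $u=e^p$. On the lower line put
$$\alpha=\frac u{1+u},\qquad \beta=\sum_l\Phi(at^lu),\qquad
\Phi(v)=\begin{cases}-\sum_{j\ge1}w_jv^j,&v<1,\\[2pt] \sum_{j\ge0}w_jv^{-j},&v>1.\end{cases}$$
On the upper line put
$$\alpha=\frac1k\sum_l\frac{u}{u-t^{\,l\operatorname{sgn}p}},\qquad \beta=\frac1k\sum_l\frac{at^lu}{1+at^lu}.$$
With primes denoting $d/dp$, each of the $k+3$ intervals gives an arc
$$y=\frac{\alpha'}{\alpha'-\beta'},\qquad x=1-(1-y)\alpha-y\beta .\tag{3}$$

**Theorem 2 (arctic curve and limit shape).**

(a) The arcs (3) join into a Jordan curve. It meets the boundary of the square exactly at the $k+3$ *contact points*
$$\Big(\frac{at^l}{1+at^l},0\Big),\quad \Big(0,\frac{at^{k-1}}{1+at^{k-1}}\Big),\quad\Big(\frac1k\sum_l\frac1{1+at^l},1\Big),\quad\Big(1,\frac1{1+a}\Big).$$
Each of the arcs of $I_1,\dots,I_{k-1}$ has exactly one cusp and is not algebraic. The other four arcs are regular and rational.

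(b) For $(x,y)$ inside the curve, $V$ has exactly one critical point in the open strip. Let $\mathfrak h(x,y)$ be the critical value. In the region cut off by the arc of an interval $I$, let $\mathfrak h=V|_I$. Then $\mathfrak h$ extends to an element of $\mathcal H$ that is $C^1$ in the open square. Its slope maps the inside of the curve bijectively onto $(0,k)^2$.

(c) For every $\varepsilon>0$ there is $\eta>0$ such that, for large $M$,
$$\mathbb P(\|h^M-\mathfrak h\|_\infty\ge\varepsilon)\le e^{-\eta M^2}.$$
For each colour $c$, the function $M^{-1}h_c(Mx,My)$ converges to $\mathfrak h/k$, uniformly in probability.

Consequently, in the four corner regions all but $o(M^2)$ dominoes have the type of the corner. We use "arctic curve" in this macroscopic sense and do not treat its fluctuations. The arcs of $I_0$ and $I_k$ lie on the arctic ellipses of a single tiling with weights $a$ and $at^{k-1}$. Theorem 3, in Section 8, gives the free energy.

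### 1.4 Method

The main new step is Proposition 8, a finite-size bound on the transfer operators. A state supported in an interval can be read as a system of particles or as a system of holes. Each reading yields a positive measure on the circle, and the two measures satisfy an exact linear relation. A linear program then bounds the free energy from above. No lower bound is needed, because the resulting variational problem has exactly the value dictated by (1).

The integral equation is of Lieb–Liniger type [LL]. The description of a limit shape by critical values is that of Kenyon and Prause [KP]. The endpoint differentiation, zero counting and calibration in Sections 4, 6 and 7 parallel the analytic part of [BO].

## 2. A symmetric form of the weight

Extend each row to all of $\mathbb Z$. Extend each tiling by W dominoes on the left and E dominoes on the right. It then covers all rows, except for the sites $\le0$ of row $0$ and the sites $>M$ of row $2M$. Conversely, induction on the rows shows that every tiling of this region with the same behaviour at infinity is such an extension.

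For two tilings, let $(\mathrm W,\mathrm N)_\circ$ count the white squares covered by a W domino of the first and an N domino of the second. Use $\bullet$ for gray squares. Define
$$\delta(\tau,\tau')=(\mathrm W,\mathrm N)_\circ+(\mathrm N,\mathrm W)_\bullet-(\mathrm S,\mathrm E)_\circ-(\mathrm E,\mathrm S)_\bullet .$$

**Lemma 4.** Every tiling has $\#\mathrm S=\#\mathrm N$, and the weight of a $k$-tiling is
$$(aq^{k-1})^{\#\mathrm S}\prod_{c<d}q^{\delta(\tau_c,\tau_d)}.\tag{4}$$

*Proof.* Place a particle of colour $c$ and site $i$ at the integer $ki+c$. To pass from a gray row to the next row, let one particle hop one site to the right for each S domino. To pass from a white row to the next, let each N particle hop one site to the left, and then translate everything one site to the right. In both steps, perform the hops one at a time from left to right.

Apart from the translations, the final configuration equals the initial one. Particles of one colour never pass each other, so every particle returns to its starting point. In particular $\#\mathrm S=\#\mathrm N$.

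Fix $c<d$. The number of passes that leave a $c$-particle to the right of a $d$-particle is
$$\#\mathrm S(\tau_c)-(\mathrm S,\mathrm E)_\circ+(\mathrm W,\mathrm N)_\circ .$$
This is the number of interactions between $c$ and $d$. The number of passes in the other direction is
$$\#\mathrm S(\tau_d)-(\mathrm E,\mathrm S)_\bullet+(\mathrm N,\mathrm W)_\bullet .$$
These two numbers are equal, so each is half of $\#\mathrm S(\tau_c)+\#\mathrm S(\tau_d)+\delta(\tau_c,\tau_d)$. Sum over $c<d$. ∎

A half-turn exchanges N with S and E with W. Combined with reversal of the colours, it changes the sign of $\delta$. This proves the symmetry claimed in Section 1.3. On total heights it acts by $h\mapsto k(y-x)+h(1-x,1-y)$.

## 3. Proof of Theorem 1

View dominoes as edges. Orient those of $\tau_c$ from white to gray and those of $\tau_{c+1}$ from gray to white. Their union consists of doubled edges and oriented loops. The difference $h_c-h_{c+1}$ at a point counts signed crossings of a ray. It is therefore the number of counterclockwise loops around the point minus the number of clockwise ones.

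Reverse one loop by exchanging its two colours. The colours are consecutive, so the only factor of (4) that changes is the one for this pair, once the factors involving each third colour are multiplied together.

In the unrotated picture, the old value of $\delta(\tau_c,\tau_{c+1})$ minus the new one receives $+1$ from each turn right→up or left→down. It receives $-1$ from each turn up→right or down→left. The total is twice the rotation index. So the counterclockwise orientation weighs $t$ times the clockwise one. (Turning numbers are used in this way in [BKW, DKOPT].)

Condition on the unoriented union and on the other colours. The loops around the point then contribute independent signs $\epsilon_j$ with $\mathbb P(\epsilon_j=1)=t/(1+t)$. Since $\mathbb E\,t^{-\epsilon_j}=1$, Markov's inequality gives
$$\mathbb P(h_c-h_{c+1}\ge n)\le t^n,\qquad 1\le c<k.$$

For the opposite inequalities we use a cyclic symmetry. Let $\tau_0$ be the extended tiling $\tau_k$ translated one site to the right. Its height satisfies $h_0\ge h_k$. For $d<k$, the translation turns the pairs
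$$(\mathrm W,\mathrm N)_\circ,\ (\mathrm N,\mathrm W)_\bullet,\ (\mathrm S,\mathrm E)_\circ,\ (\mathrm E,\mathrm S)_\bullet\quad\text{of }(\tau_d,\tau_k)$$
bijectively into the pairs
$$(\mathrm N,\mathrm W)_\bullet,\ (\mathrm W,\mathrm N)_\circ,\ (\mathrm E,\mathrm S)_\bullet,\ (\mathrm S,\mathrm E)_\circ\quad\text{of }(\tau_0,\tau_d).$$
Thus $\delta(\tau_d,\tau_k)=\delta(\tau_0,\tau_d)$, and (4) has the same form in terms of $(\tau_0,\dots,\tau_{k-1})$.

The regions tiled by $\tau_0$ and $\tau_1$ differ in two squares. Their union therefore contains, besides loops, one simple path from the bottom row to the top row. This path contributes at most $1$ to $h_0-h_1$. The loop argument gives $\mathbb P(h_0-h_1>n)\le t^n$.

Outside an event of probability at most $kt^n$, we now have $h_c\le h_{c+1}+n$ for all $c$ modulo $k$. The theorem follows. ∎

## 4. The functions $A$ and $B$

Write $K$ also for convolution with $K$, and $1_\theta$ for the indicator of $[-\theta,\theta]$. With $q=e^{-\gamma}$,
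$$1-w_j=q^{|j|}\,\frac{\sinh((k-1)j\gamma)}{\sinh(kj\gamma)}.$$
The two factors are the multipliers of harmonic extension in a disc, and in a cylinder with zero data on one end. By the maximum principle, $K$ preserves nonnegative functions. It also preserves odd functions that are nonnegative on $[0,\pi]$.

The kernel is smooth with integral $1-1/k$. So for smooth $F$ on the circle, the equation
$$F^\theta=F+K(1_\theta F^\theta)$$
has a unique solution, given by the Neumann series and smooth in $(\theta,\phi)$. Put $DF(\theta)=F^\theta(\theta)$ and $\kappa=D1=Z_\theta(\theta)\ge1$. Then $\kappa(0)=1$ and $\kappa(\pi)=k$.

**Lemma 5.** We have $\rho'=\kappa^2/\pi$. On $\mathbb S$, both $A$ and $B$ are smooth and solve the elliptic equation
$$\chi_{pp}+\rho'(\theta)^2\chi_{\rho\rho}=0.\tag{5}$$
On the boundary, $A_{\rho p}=\alpha$ and $B_{\rho p}=-\beta$.

*Proof.* Let $R_\pm=(K(\cdot\mp\theta))^\theta$. Differentiating the integral equation, and integrating by parts for the second identity, gives
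$$\partial_\theta F^\theta=R_+F^\theta(\theta)+R_-F^\theta(-\theta),\qquad
\partial_\phi F^\theta=(F')^\theta-R_+F^\theta(\theta)+R_-F^\theta(-\theta).$$
Taking $F=1$ shows that $2R_-(\theta)=\kappa'/\kappa$. Hence
$$(DF)'=D(F')\pm\frac{\kappa'}{\kappa}DF,$$
with $+$ for even $F$ and $-$ for odd $F$.

Let $F$ be even and put $m_F(\theta)=\int F\,d\mu_\theta$. Symmetry of $K$ gives $\int_{-\theta}^\theta FR_\pm=DF-F(\theta)$, so $m_F'=\kappa DF/\pi$. It follows that $\rho'=\kappa^2/\pi$ and
$$\frac{dm_F}{d\rho}=\frac{DF}\kappa,\qquad \Big(\frac{DF}{\kappa}\Big)'=\frac{D(F')}\kappa,\qquad(\kappa D(F'))'=\pi m_{F''}'.$$
Integrating the last identity from $0$ yields $\rho'^2\,d^2m_F/d\rho^2=m_{F''}$.

The definitions give $(1-K)\mu_\theta+\nu_\theta=d\phi/2\pi$. Therefore
$$A=m_f,\qquad B=\sum_l(p+\log at^l)_+-m_{(1-K)g}.$$
Except at finitely many values of $p$, the functions $f$ and $g$ are harmonic in $(p,\phi)$, and (5) follows. The defining integrals of $A$ and $B$ are smooth on all of $\mathbb S$, so (5) holds throughout.

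At $\theta=0$ we get $A_\rho=f(0)$ and $B_\rho=-((1-K)g)(0)$. At $\theta=\pi$ we get $kA_\rho=((1-K)^{-1}f)(\pi)$ and $kB_\rho=-g(\pi)$. Expanding in Fourier series gives $\alpha$ and $\beta$. ∎

The functions $A$ and $B$ extend continuously to the punctures. They solve a linear program.

**Lemma 6.** Let $\mu,\nu$ be positive measures on the circle such that $(1-K)\mu+\nu=d\phi/2\pi$ and $\mu$ has mass $\rho(\theta)$. If $p$ is not the real part of a puncture, then $\int f\,d\mu\le A$ and $\int g\,d\nu\le B$.

*Proof.* Let $F$ be smooth, even and nonincreasing on $[0,\pi]$. Choose $\lambda$ so that $e=(F-\lambda)^\theta$ vanishes at $\pm\theta$. Then $e'=(F')^\theta\le0$ on $[0,\pi]$, so $e_+=1_\theta e$. Thus $F-\lambda=(1-K)e_+-e_-$, and
$$\int F\,d\mu=\lambda\rho+\int e_+\frac{d\phi}{2\pi}-\int e_+\,d\nu-\int e_-\,d\mu .$$
The last two integrals are nonnegative and vanish for $(\mu_\theta,\nu_\theta)$. Hence $\int F\,d\mu\le\int F\,d\mu_\theta$.

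Apply this to $F=f$ and to $F=-(1-K)g$. To check monotonicity of the latter, note that up to a constant $g$ is a sum of functions $\log|1-re^{\mathrm i\phi}|$ with $0<r<1$. For $0\le\phi\le\pi$,
$$\partial_\phi(1-K)\log|1-re^{\mathrm i\phi}|=\sum_{m\ge0}\big(\Sigma(rt^{km})-\Sigma(rt^{km+1})\big)\ge0,$$
because $\Sigma(r)=\sin\phi/(r+r^{-1}-2\cos\phi)$ is nondecreasing on $(0,1)$. ∎

Put $H=A+B$ and
$$\sigma(\rho,J)=\inf_{p\in\mathbb R}\big(H(\rho,p)-pJ\big),\qquad(\rho,J)\in[0,k]^2 .$$
The function $H-kp_+$ is bounded, so $\sigma$ is bounded.

The $p$-derivatives of $f$ and $g$ are combinations of constants and Poisson kernels. Hence $H_p$ is a bounded solution of (5). Its boundary values are nondecreasing in $p$, and its limits at $p=-\infty$ and $p=+\infty$ are $0$ and $k$. Apply the maximum principle for bounded solutions to differences of translates of $H_p$, and then the strong maximum principle to $H_{pp}$. This gives $H_{pp}>0$ in the open strip.

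So $\zeta\mapsto(\rho,H_p)$ maps the open strip bijectively onto $(0,k)^2$. By (5), $H$ is strictly concave in $\rho$. For any $\zeta\in\mathbb S$ and $J=H_p$, it follows that $\sigma(\rho,J)=H-pJ$ and
$$\sigma(\tilde\rho,\tilde J)<\sigma(\rho,J)+H_\rho\,(\tilde\rho-\rho)-p\,(\tilde J-J)\qquad\text{for }(\tilde\rho,\tilde J)\ne(\rho,J).\tag{6}$$
Indeed, the left side is at most $H(\tilde\rho,p)-p\tilde J$, which is at most the right side. Equality forces first $\tilde\rho=\rho$ and then $\tilde J=H_p$.

## 5. The transfer operators

For $s>0$, define an operator on $\ell^2$ of the $n$-element subsets of $\mathbb Z$ by
$$\mathcal T_s(u)|\Lambda\rangle=\sum u^{|\Lambda_1|}s^{\rm cr}\,|\Lambda_0\cup(\Lambda_1+k)\rangle .$$
The sum is over decompositions $\Lambda=\Lambda_0\sqcup\Lambda_1$ with $\Lambda_0\cap(\Lambda_1+k)=\emptyset$. The exponent cr counts pairs $X\in\Lambda_1$, $X'\in\Lambda_0$ with $X<X'<X+k$.

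By (4), particles pass from a white row to the next row with the weights of $\mathcal T_q(1)$. After reflecting $\mathbb Z$, holes pass from a gray row to the next row with the weights of $\mathcal T_{1/q}(aq^{k-1})$.

### 5.1 Particles and holes

Let $b_X$ move an element from $X$ to $X+k$, with a factor $s$ for each element in between, and give $0$ if the move is impossible. These are Lam's ribbon Schur operators [La].

For a finite interval $I$, the compression $\mathcal T^I_s(u)$ to subsets of $I$ equals $\prod(1+ub_X)$. The product is over $X$ with $X,X+k\in I$, and larger $X$ act first. Elements only move to the right, so compression commutes with products, inverses and logarithms of these power series.

The map $\Lambda\mapsto-(I\setminus\Lambda)$ turns $b_X$ at $s=q$ into $q^{k-1}b_{-X-k}$ at $s=1/q$, and it reverses the order of the positions. Since $b_X^2=0$, it identifies
$$\mathcal T_q^I(-u)^{-1}=\mathcal T^{-I}_{1/q}(q^{k-1}u).\tag{7}$$

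### 5.2 The spectrum

**Lemma 7.** The coefficients of $\mathcal T_s(u)$ are commuting normal operators. At a point of their joint spectrum, write the value of $\mathcal T_s(u)$ as $\prod_{i=1}^n(1+uz_i)$.

(a) If $s=q$, then $|z_i|=1$ for all $i$.

(b) If $s=1/q$, there is a positive measure $\nu_z$ of mass $n/k$ such that, for all complex $u$,
$$\sum_i\log|1+q^{k-1}uz_i|\le\int\sum_l\log|1-t^lue^{\mathrm i\phi}|\,d\nu_z(\phi),$$
with equality for small $u$.

The equality determines the Fourier coefficients of $\nu_z$, so $\nu_z$ depends continuously on $z$.

*Proof. Step 1: the Hecke algebra.* We use the $q$-wedge construction, as in [KMS]. On $\ell^2(\mathbb Z^n)$, let $T_i|X\rangle=-s|X\rangle$ if $X_i=X_{i+1}$. Otherwise let
$$T_i|X\rangle=|\dots,X_{i+1},X_i,\dots\rangle+(s^{-1}-s)\,1_{X_i>X_{i+1}}|X\rangle .$$
Let $\omega|X\rangle=|X_2,\dots,X_n,X_1+k\rangle$.

The $T_i$ are self-adjoint. They form the standard tensor representation of the Hecke algebra with relation $(T_i-s^{-1})(T_i+s)=0$. The operator $\omega$ is unitary, with $\omega T_{i+1}=T_i\omega$ and $\omega^2T_1=T_{n-1}\omega^2$. So these operators represent the affine Hecke algebra of $GL_n$, in which $\omega^n$ is central.

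Let $\Pi$ be the symmetrizer, that is, the orthogonal projection onto the space where all $T_i=s^{-1}$. We use two standard facts [NR].

- The elements $Y_i=T_i\cdots T_{n-1}\,\omega\,T_1^{-1}\cdots T_{i-1}^{-1}$ commute, and symmetric polynomials in them are central.
- For a partition $\lambda=(\lambda_1,\dots,\lambda_n)$, Macdonald's formula holds:
$$P_\lambda(Y;s^2)\,\Pi=C_\lambda\,\Pi Y^\lambda\Pi.\tag{8}$$
Here $P_\lambda$ is the Hall–Littlewood polynomial, and $C_\lambda$ is the Gaussian multinomial coefficient in $s^2$ of the multiplicities of the entries of $\lambda$.

The range of $\Pi$ has an orthonormal basis $|\Lambda\rangle\propto\sum s^{-\operatorname{inv}(X)}|X\rangle$, where $X$ runs over the orderings of an $n$-element set $\Lambda$. Summing over the orderings of $\Lambda_0$ and $\Lambda_1$, with $|\Lambda_1|=r$, gives
$$\langle\Lambda_0\cup(\Lambda_1+k)|\,\omega^r|\Lambda\rangle=s^{r(n-r)+\rm cr}\Big/\binom nr_{s^2}.$$
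Now $Y_1\cdots Y_r=(T_r\cdots T_{n-1}\omega)^r$ is a product of $r(n-r)$ generators $T_i$, times $\omega^r$. Also $P_{(1^r)}$ is the elementary symmetric polynomial $e_r$. So (8) gives
$$e_r(Y)\Pi=s^{-r(n-r)}\binom nr_{s^2}\Pi\omega^r\Pi .$$
Hence $\mathcal T_s(u)=\prod(1+uY_i)$ on the range of $\Pi$. Moreover $e_n$ is unitary and $e_r^*=e_{n-r}e_n^{-1}$. This proves normality. It also shows that the multiset $\{z_i\}$ is invariant under $z\mapsto1/\bar z$.

*Step 2: $\|Y_1^j\|$ grows at most polynomially.* Call the first entry of $X$ active and the others passive. In $Y_1=T_1\cdots T_{n-1}\omega$, the active entry increases by $k$ and then meets each of the $n-1$ passive slots. At a meeting, one of three things occurs:

- the entries pass, with coefficient $1$;
- they are equal, and the coefficient is $-s$;
- the passive entry is larger and they exchange roles, with coefficient $s^{-1}-s$.

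After an event of either of the last two kinds, that slot is smaller than the active entry at all later meetings. So each slot has at most one such event.

Thus $Y_1^j$ is a sum over at most $(2j+1)^{n-1}$ histories. Each history is a bounded multiple of an injective partial map on basis vectors, which proves the claim. By (8) and [Ma, III.2],
$$\prod_i\frac{1-s^2uz_i}{1-uz_i}=1+(1-s^2)\sum_{j\ge1}P_{(j)}(z;s^2)u^j\quad\text{has no pole in }|u|<1.\tag{9}$$
For $s<1$, the pole coming from a $z_i$ of maximal modulus cannot cancel. So all $|z_i|\le1$, and the symmetry gives (a).

*Step 3: proof of (b).* By (7), the coefficient of $u^j$ in $\mathcal T_{1/q}(-q^{k-1}u)^{-1}$ has entries in $[0,1]$. At most $(j+1)^n$ of them are nonzero in any row or column. Hence $|z_i|\le q^{1-k}$.

Let $F(v)=\sum\log|1-vz_i|$. The symmetry gives $F(v)=n\log|v|+F(1/\bar v)$. Together with (9), this shows that
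$$q^n\prod_i\frac{1-vz_i/q}{1-qvz_i}$$
is a finite Blaschke product, with zeros in $q^k\le|v|<1$. Therefore $\Gamma(v)=F(qv)-F(v/q)-n\log q$ is the Green potential in the unit disc of a positive measure on that annulus.

Sweep this measure onto the circle $|v|=q^k$. That is, replace $\Gamma$ in the open annulus by its greatest harmonic minorant. The result $\tilde\Gamma$ satisfies $\tilde\Gamma\le\Gamma$, with equality for $|v|<q^k$, and
$$\tilde\Gamma(v)=\int\log\Big|\frac{1-q^kve^{\mathrm i\phi}}{q^k-ve^{\mathrm i\phi}}\Big|\,d\tilde\nu(\phi)$$
for a positive measure $\tilde\nu$. Setting $v=0$ shows that its mass is $n/k$. Define
$$\tilde F(v)=\int\sum_l\log|1-q^{2l-k+1}ve^{\mathrm i\phi}|\,d\tilde\nu(\phi),\qquad \Delta=\tilde F-F .$$
The sum over $l$ telescopes, giving
$$\Delta(v/q)-\Delta(qv)=\Gamma(v)-\tilde\Gamma(v)\ge0\qquad\text{for almost every }|v|\le1 .$$
Since $\Delta(0)=0$, iteration gives $\Delta\ge0$ almost everywhere in the unit disc, and $\Delta=0$ near $0$. As $\Delta(v)=\Delta(1/\bar v)$, we have $F\le\tilde F$ almost everywhere. Both functions are subharmonic, so this holds everywhere. Put $v=-q^{k-1}u$ and rotate $\tilde\nu$ by $\pi$. ∎

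### 5.3 The norm bound

**Proposition 8.** Let $\Omega$ be a unit vector supported on $n$-element subsets of an interval of $k(L-1)$ integers. Then
$$\|\mathcal T_q(e^p)\Omega\|\le e^{LA(n/L,\;p)},\qquad\|\mathcal T_{1/q}(aq^{k-1}e^p)\Omega\|\le e^{LB(k-n/L,\;p)},$$
where the first argument of $A$ and $B$ is $\rho$.

*Proof.* Let $\Psi$ be a unit vector supported on subsets of fixed size of an interval $I$ of $kL$ integers. Let $\Psi^*$ be its image under $\Lambda\mapsto-(I\setminus\Lambda)$. Define two positive measures on the circle:

- $\mu$ is the mean of $\sum_i\delta_{z_i}$ under the spectral measure of $\Psi$ at $s=q$;
- $\nu$ is the mean of $\nu_z$ under the spectral measure of $\Psi^*$ at $s=1/q$.

Take logarithms in (7), evaluate in the state $\Psi$, and take real parts. For small complex $u$, Lemma 7 gives
$$\int\log|1-ue^{\mathrm i\phi}|\,d\mu+\int\sum_l\log|1-t^lue^{\mathrm i\phi}|\,d\nu=0 .$$
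So the Fourier coefficients satisfy $w_j\hat\mu_j+\hat\nu_j=0$ for $j\ne0$. Counting particles and holes gives $w_0\hat\mu_0+\hat\nu_0=L$. Therefore
$$(1-K)\mu+\nu=L\,\frac{d\phi}{2\pi},$$
and Lemma 6 applies to $(\mu/L,\nu/L)$.

Let $\mathcal T$ be either operator in the statement. We may assume $\mathcal T\Omega\neq0$. The unit vector $\Omega'=\mathcal T\Omega/\|\mathcal T\Omega\|$ is supported in an interval of $kL$ integers. Its spectral measure has density $|\mathcal T|^2/\|\mathcal T\Omega\|^2$ with respect to that of $\Omega$. Since relative entropy is nonnegative,
$$\log\|\mathcal T\Omega\|\le\langle\Omega',\log|\mathcal T|\,\Omega'\rangle .$$
In the first case take $\Psi=\Omega'$, so that the right side is $\int f\,d\mu$. In the second take $\Psi^*=\Omega'$, so that it is at most $\int g\,d\nu$ by Lemma 7(b). Lemma 6 gives the claim for all but finitely many $p$, and continuity gives the rest. ∎

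## 6. The critical point: proof of Theorem 2(a) and (b)

Define
$$U=(1-x)p-(1-y)A_\rho+yB_\rho,\qquad G=U_p-\mathrm iU_\theta .$$
By (5), $V_\theta=\rho'U_p$ and $V_p=-\rho'U_\theta$. So $U$ and $V$ have the same critical points, and $\operatorname{div}(\rho'\nabla U)=0$. On the boundary of $\mathbb S$,
$$U_\theta=0,\qquad U_p=1-x-(1-y)\alpha-y\beta .$$

Reflect $U$ evenly to the punctured cylinder $\mathbb C/2\pi\mathrm i\mathbb Z$. Then $G$ is locally Lipschitz and $|\bar\partial G|\le C|G|$. By the similarity principle [Ve], $G$ is locally a holomorphic function times a continuous nonvanishing one. So its zeros are isolated and have positive orders, equal to their winding numbers.

At the two ends, the definitions give
$$G=1-x+O(e^p)\quad(p\to-\infty),\qquad G=-x+O(e^{-p})\quad(p\to+\infty).\tag{10}$$
Differentiating the definition of $A$ gives
$$A_\rho=\frac{f(\theta)}{\kappa}+\frac1{2\pi\rho'}\int_{-\theta}^\theta f\,\partial_\theta Z_\theta\,d\phi .$$
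The gradient of the integral is at most logarithmically singular at the puncture. The same argument applies to $B$. Near a puncture $\zeta_0$ we therefore have
$$G=-r\Big(\frac1{\zeta-\zeta_0}+O\big(\big|\log|\zeta-\zeta_0|\big|\big)\Big)+O(1),\tag{11}$$
where $r=y$ on the lower line and $r=(1-y)/k$ at $\mathrm i\pi$.

Call a zero of $G$ in $\mathbb S$ *distinguished* if it is interior, or if it lies on the boundary and $U_{pp}\le0$ there.

**Lemma 9.** For each $\xi=(x,y)\in(0,1)^2$ there is exactly one distinguished zero $\zeta(\xi)$, and it depends continuously on $\xi$. It is simple unless it lies on the boundary with $U_{pp}=0$.

*Proof.* By (10), (11) and the argument principle, $G$ has $k+1$ zeros on the cylinder. On each of $I_1,\dots,I_{k-1}$, the function $U_p$ runs from $-\infty$ to $+\infty$, so it has an odd number of zeros. On each of the other four intervals it has an even number.

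This accounts for all but two zeros. Either those two form a conjugate pair of simple interior zeros, or they lie on a single interval. In each case, the sign changes of $U_p$ show that exactly one zero is distinguished.

By (10) and (11), any zero satisfies
$$|p|\le C+|\log (x(1-x))|,\qquad \operatorname{dist}(\zeta,\text{punctures})\ge y(1-y)/C.\tag{12}$$
The function $U_\theta/\sin\theta$ is smooth on $\mathbb S$ and equals $\pm U_{pp}$ on the boundary. Hence a limit of distinguished zeros is distinguished. Continuity follows from uniqueness and (12). ∎

Let $\mathcal L$ be the set of $\xi$ for which $\zeta(\xi)$ is interior. Let $\mathcal A$ be the set for which it is a multiple boundary zero. Off $\mathcal A$, the map $\zeta(\xi)$ is smooth by the implicit function theorem, and a simple boundary zero stays on the boundary.

**Lemma 10.** For each $\zeta\in\mathbb S$, the linear equations $U_p=U_\theta/\sin\theta=0$ have a unique solution $\xi(\zeta)\in\mathbb R^2$. It lies in $(0,1)^2$.

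*Proof.* Consider the homogeneous family $U=c_1p-c_2A_\rho+c_3B_\rho$, and put $c_4=c_2+c_3-c_1$.

Suppose that $c_1,\dots,c_4$ are nonzero and not all of one sign. The cyclic sequence $c_1,c_3,c_4,c_2$ then has at least two sign changes. By (10) and (11), these force zeros on at least two of $I_0,I_k,I_{\rm W},I_{\rm N}$. With the zeros on $I_1,\dots,I_{k-1}$, this exhausts the count $k+1$. So there is no interior zero, and each interval has at most one zero, counted with multiplicity.

Winding numbers are stable under perturbation. Hence an interior or multiple zero is also impossible for any nonzero limit of such coefficients. A nontrivial solution of our two homogeneous equations must therefore have all $c_i$ of the same strict sign. In particular $c_2+c_3\ne0$, so the solution space is one-dimensional. Normalize $c_2+c_3=1$. ∎

Thus $\zeta\mapsto\xi(\zeta)$ is a smooth homeomorphism from $\mathbb S$ onto $\mathcal L\cup\mathcal A$. On the boundary it is given by (3).

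**The contact points.** At a lower puncture $\beta$ has a simple pole, so (3) gives $y\to0$ and $1-x\to\alpha$. At the upper puncture $\alpha$ has a simple pole, so $y\to1$ and $1-x\to\beta$. At the ends,
$$(1-y)\alpha+y\beta=\begin{cases}\epsilon\,(1-y-ay)\,u+O(u^2),&u\to0,\\ 1-\epsilon\,(1-y-a^{-1}t^{1-k}y)\,u^{-1}+O(u^{-2}),&u\to\infty,\end{cases}\tag{13}$$
where $\epsilon=1$ on the lower line and $\epsilon=-\frac1k\sum_lt^l$ on the upper line. Along an arc, $y$ tends to the zero of the bracket. These limits are the stated contact points.

So the arcs form a Jordan curve. The set $\mathcal L$ is a component of $(0,1)^2\setminus\mathcal A$ adjacent to every arc, so it is the inside. By continuity, $\zeta$ maps each other component into the interval of its arc.

**The cusps.** Differentiating $U_p=U_{pp}=0$ along an arc gives
$$x'=(\alpha-\beta)y',\qquad(\alpha'-\beta')y'=-U_{ppp}.$$
Singular points of the arc are thus triple zeros of $U_p$. By the count in Lemma 9, these occur only on $I_1,\dots,I_{k-1}$.

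On those intervals $\alpha'-\beta'=\alpha'/y>0$. A triple zero is the only zero on its interval, so $U_{pppp}>0$ there, and hence $y''<0$. Every critical point of $y$ along the arc is therefore a nondegenerate maximum. Since $y\to0$ at both ends, there is exactly one. It is an ordinary cusp, because $(\alpha-\beta)'\ne0$.

On $I_j$ with $0<j<k$, summing the series shows that $\beta$ continues meromorphically in $u$ with poles at $at^ju=t^{-km}$ for all $m\ge0$. The coefficients $\alpha,\beta$ of the tangent lines are then algebraically independent, so the arc is not algebraic. On $I_0$ we have $\beta=au/(au-1)$, and on $I_k$ the same formula holds with $at^{k-1}$ in place of $a$. This proves (a).

**Lemma 11.** Let $\xi$ tend to a point of an open side of the square that is not a contact point. Then $\zeta(\xi)$ eventually lies on the boundary of $\mathbb S$. Moreover:

- for the side $y=0$, it lies on the lower line;
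- for the side $y=1$, it tends to the point of the upper line where $\beta=1-x$;
- for the side $x=1$ we have $p\to-\infty$, and for $x=0$ we have $p\to+\infty$.

*Proof.* By uniqueness, it suffices to find such a boundary zero with $U_{pp}<0$. At $y=0$ one exists because $\alpha'>0$ and $\alpha$ runs from $0$ to $1$ along the lower line. It is not a puncture, so it persists for nearby $\xi$. The same argument applies to $\beta$ on the upper line at $y=1$. For the other two sides, use (13) on the line where $\epsilon$ times the bracket is positive. ∎

**The height function.** Put $\mathfrak h(\xi)=V(\zeta(\xi);\xi)$ and $\varphi(\xi)=U(\zeta(\xi);\xi)$. From now on $p$, $\rho$, $J=H_p$ and $H_\rho$ are evaluated at $\zeta(\xi)$. Off $\mathcal A$, criticality gives
$$\nabla\mathfrak h=(-\rho,J),\qquad\nabla\varphi=(-p,H_\rho).\tag{14}$$

The set $\mathcal A$ is removable in the following sense: the divergence theorem holds for a continuous vector field that is $C^1$, with locally bounded divergence, off $\mathcal A$. Indeed, within a compact set only $O(1/\varepsilon)$ squares of an $\varepsilon$-grid meet $\mathcal A$, and the flux out of each is uniformly $o(\varepsilon)$.

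So (14) holds throughout the open square, and $\mathfrak h$ and $\varphi$ are $C^1$ there. Lemma 11 and (2) give $\mathfrak h(x,0)=0$ and $\mathfrak h(x,1)=k(1-x)$. Since $0\le\mathfrak h_y\le k$, the values on the other two sides are forced. Thus $\mathfrak h\in\mathcal H$. The statement about slopes follows from Lemma 10 and Section 4. This proves (b).

## 7. The variational problem

For $h\in\mathcal H$, let
$$\mathcal E(h)=\iint_{[0,1]^2}\sigma(-h_x,h_y)\,dx\,dy.$$

**Proposition 12.** The function $\mathfrak h$ is the unique maximizer of $\mathcal E$, and
$$\mathcal E(\mathfrak h)=\frac12\sum_l\log(1+at^l).$$

*Proof.* Let $h\ne\mathfrak h$ and $v=h-\mathfrak h$. By (6) and (14),
$$\sigma(-h_x,h_y)=\sigma(\rho,J)+\varphi_xv_y-\varphi_yv_x-R,$$
where $R\ge0$, and $R>0$ wherever $\nabla v\ne0$.

The truncation $\operatorname{sgn}(v)(|v|-\varepsilon)_+$ has compact support in the open square. Hence the Jacobian term integrates to zero over $\{|v|>\varepsilon\}$. Letting $\varepsilon\to0$ gives $\mathcal E(\mathfrak h)-\mathcal E(h)=\iint_{v\ne0}R>0$.

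To compute the value, write $\sigma=H-pJ$ and put $\iota=\mathfrak h+x\rho-yJ=\rho-A_p$. Both functions are bounded. Consider the continuous vector field
$$Q=(x\sigma-\iota H_\rho,\;y\sigma-\iota p).$$
Let $\mathcal D=x\partial_x+y\partial_y$. Off $\mathcal A$, (14) gives
$$\partial_xH_\rho+p_y=0,\qquad \iota_x=\mathcal D\rho,\qquad\iota_y=-\mathcal DJ,\qquad\mathcal D\sigma=H_\rho\,\mathcal D\rho-p\,\mathcal DJ .$$
Therefore $\operatorname{div}Q=2\sigma$. So $2\mathcal E(\mathfrak h)$ is the limit of the flux of $Q$ out of $[\varepsilon,1-\varepsilon]^2$.

By (12), $|p|\le C+|\log (x(1-x))|$ and $|H_\rho|\le C+C|\log (y(1-y))|$. We may therefore use dominated convergence and Lemma 11 on each side.

On the boundary of $\mathbb S$, the function $\iota$ equals $k$ on $I_{\rm N}$ and $0$ elsewhere. The function $\sigma$ vanishes on $I_0$, $I_{\rm N}$ and $I_{\rm W}$. Also $H_\rho\to0$ as $p\to-\infty$. Hence the bottom, left and right sides contribute nothing. On the top side $1-x=\beta(p)$, and the contribution is
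$$-k\int_{-\infty}^0p\,\beta'(p)\,dp=k\int_{-\infty}^0\beta(p)\,dp=\sum_l\log(1+at^l).\qquad∎$$

## 8. Convergence and free energy

An *$L$-box* consists of $L$ consecutive sites in each of $2L+1$ consecutive rows. A *pattern* specifies the dominoes of all colours that cover it. The weight of a pattern is the product of the factors of (4) at squares of the box, where the factor of an S domino sits at its white square.

Let $\mathcal Z_L(\rho,J,\varepsilon)$ be the total weight of the patterns whose total height is within $\varepsilon L$ of an affine function of slope $(\rho,J)$.

**Theorem 3 (free energy).** For $(\rho,J)\in[0,k]^2$,
$$\lim_{\varepsilon\to0}\ \limsup_{L\to\infty}L^{-2}\log\mathcal Z_L(\rho,J,\varepsilon)\le\sigma(\rho,J).$$
For $(\rho,J)\in(0,k)^2$ equality holds, also with $\liminf$ in place of $\limsup$.

*Proof of the upper bound.* Fix $p$ and give each S and W domino an extra factor $e^p$. This multiplies the weight of each pattern by $\exp(pL^2(J+O(\varepsilon)))$. Fix the dominoes on the boundary squares of the box, for which there are $e^{O(L)}$ choices.

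The sum over the remaining dominoes is a matrix entry of a product of $2L$ nonnegative matrices. Up to bounded factors, these are dominated alternately by submatrices of $\mathcal T_q(e^p)$ and of $\mathcal T_{1/q}(aq^{k-1}e^p)$. Each acts on $L+O(1)$ sites, with $(\rho+O(\varepsilon))L$ particles or $(k-\rho+O(\varepsilon))L$ holes.

By Proposition 8 and continuity of $A$ and $B$, the product of their norms is at most $\exp(L^2(H(\rho,p)+o(1)))$, as $L\to\infty$ and then $\varepsilon\to0$. Remove the extra factors and minimize over $p$. ∎

*Proof of Theorem 2(c).* We use a covering argument, as in [CKP]. Fix $h\in\mathcal H$ and $\eta>0$. Almost every point is both a point of differentiability of $h$ and a Lebesgue point of $\sigma(-h_x,h_y)$. At such a point, choose $\varepsilon$ so that the upper bound above holds with error $\eta$.

Every sufficiently small square centred at that point, of side $\ell$ say, has two properties. The function $h$ is within $\varepsilon\ell/2$ of its tangent plane on the square. The mean of $\sigma(-h_x,h_y)$ over the square is within $\eta$ of its value at the centre. By Vitali's theorem, finitely many disjoint such squares cover area at least $1-\eta$.

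Apply the upper bound in each of these squares. The uncovered region contributes a factor at most $e^{C\eta M^2}$, since the local weights are bounded. So there is a neighbourhood $\mathcal U$ of $h$ such that, for large $M$,
$$\mathcal Z_M\,\mathbb P(h^M\in\mathcal U)\le\exp\big(M^2(\mathcal E(h)+C\eta)\big).\tag{15}$$

By (1) and Proposition 12, $M^{-2}\log\mathcal Z_M\to\mathcal E(\mathfrak h)$, and $\mathcal E(h)<\mathcal E(\mathfrak h)$ for $h\ne\mathfrak h$. So every $h\neq\mathfrak h$ has a neighbourhood whose probability is exponentially small in $M^2$. Compactness of $\mathcal H$ gives the first claim. The second follows from Theorem 1 and a union bound over the $(M+1)^2$ points. ∎

*Proof of equality in Theorem 3.* By Theorem 2(b), any $(\rho,J)\in(0,k)^2$ is the slope of $\mathfrak h$ at some point. Suppose that, for some $\varepsilon,d>0$ and infinitely many $L$,
$$\mathcal Z_L(\rho,J,\varepsilon)\le e^{L^2(\sigma(\rho,J)-2d)}.$$
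Fix a small square of side $\ell$ around that point. Use it as one square of the covering for $h=\mathfrak h$, and take $M=\lceil L/\ell\rceil$. The exponent in (15) improves to $M^2(\mathcal E(\mathfrak h)-d\ell^2+C\eta)$. For small $\eta$, this contradicts $\mathbb P(h^M\in\mathcal U)\to1$. ∎
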